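# Compact conformally flat Hermitian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify compact, locally conformally flat Hermitian manifolds in every complex dimension $n\ge3$. Each is either conformal to a flat manifold or a Hopf manifold with its standard structure. The proof uses the Jacobian of the Baird–Wood implicit equation to factor every power of the Laplacian in a conformally invariant way. We also prove a sharp Liouville theorem for orthogonal complex structures in real dimension six, with no energy hypothesis.

## 1. Introduction

An *orthogonal complex structure* (OCS) on a Riemannian manifold is a smooth integrable almost complex structure that preserves the metric. The notion is conformally invariant. It is therefore a basic problem to find the compact Hermitian manifolds whose Riemannian metric is locally conformally flat. Throughout, $n$ is the complex dimension.

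### Previous results

- Pontecorvo [P] solved the problem for $n=2$ in 1992. The answer consists of flat surfaces, Hopf surfaces and quotients of $S^2\times\mathbb H^2$.
- Vaisman [V] solved it in all dimensions for metrics locally conformal to flat *Kähler* metrics.
- Blanchard and LeBrun (see [L]) excluded the round $S^6$. Gauduchon [G] excluded conformally flat classes of negative Yamabe type.
- Borisov, Salamon and Viaclovsky [BSV] classified the OCSs on $S^6$ minus a finite set under the assumption $\int|\nabla J|^6<\infty$. They remarked that this gives a partial classification of conformally flat Hermitian threefolds.
- The flat case was solved by Khan, Yang and Zheng [KYZ] for $n=3$, and by Wang, Yau and Zheng [WYZ] for all $n$ in 2026.

To my knowledge, the general problem was open in every dimension $n\geq3$.

### New results

**Theorem A.** *Let $(M,J,g)$ be a compact connected Hermitian manifold of complex dimension $n\ge3$ whose Riemannian metric is locally conformally flat. Then one of the following holds.*

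1. *The metric $g$ is globally conformal to a flat metric.*
2. *$(M,J,[g])$ is isomorphic to $(\mathbb C^n\setminus\{0\})/\Gamma$ with the standard complex and conformal structures, for a discrete group $\Gamma\subset\mathbb R_{>0}\times U(n)$.*

In case 1, [WYZ, Theorem 1] says that a finite cover of $M$ is a flat complex torus or an *affine BSV torus*. The latter is a flat real torus fibred over an abelian variety, whose fibres carry constant OCSs depending holomorphically on the base point. Theorem A thus completes the classification.

In particular, $\pi_1(M)$ is virtually abelian. So in real dimension at least six, no conformally flat metric admits an OCS on a connected sum of two or more copies of $S^1\times S^{2n-1}$, or on the product of a sphere with a compact hyperbolic manifold.

A *warped product* on $\mathbb R^6=\mathbb C\oplus\mathbb R^4$ is an OCS of the form $J_{(s,\xi)}=i\oplus F(s)$, where $F:\mathbb C\to SO(4)/U(2)=\mathbb{CP}^1$ is holomorphic. An OCS is *balanced* if its divergence vanishes. We write $\mathcal H^s$ for Hausdorff measure.

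**Theorem B.**

1. *Every OCS on Euclidean $\mathbb R^{2n}$, $n\ge3$, is balanced.*
2. *Let $\Lambda\subset S^6$ be closed with $\mathcal H^2(\Lambda)=0$. Every OCS on $S^6\setminus\Lambda$ is Möbius equivalent to the restriction of a warped product on $\mathbb R^6$. This fails for some $\Lambda$ with $\mathcal H^2(\Lambda)<\infty$.*

Part 2 removes the energy hypothesis of [BSV] and allows infinite singular sets. It is the six-dimensional counterpart of the Liouville theorem of Salamon and Viaclovsky [SV].

### Method

Baird and Wood [BW] describe an OCS on a Euclidean domain by an implicit equation $q-M(z)\bar q=h(z)$, with $M$ skew-symmetric and holomorphic. They compute Laplacians from the Jacobian of this equation and so construct harmonic morphisms. We treat $\bar q$ as an independent variable. Their Jacobian then becomes a polynomial on each $(0,1)$-tangent space, and it yields the following identity.

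**Theorem C.** *An OCS on an open subset of $\mathbb R^{2n}$ determines, for each $k\ge1$, a Möbius covariant differential operator $D_k$ of order $k$ such that*
$$D_k^*D_k=c_k(-\Delta)^k,\qquad c_k=\frac{(n-1)!}{k!\,(n+k-1)!}.$$

The case $k=1$ recovers Gauduchon's theorem and makes $M$ a Kleinian quotient $(S^{2n}\setminus\Lambda)/\Gamma$. The cases $k\le n-1$, applied with coefficients in unitary representations of $\Gamma$, force $\dim\Lambda\le1$. Once round circles are excluded, a fixed point count determines the Jacobian explicitly. It singles out one point of $\Lambda$, which $\Gamma$ must fix.

### Results used

Besides textbook material, we use three theorems.

**(SY)** (Schoen–Yau [SY], completed in [LUY, CL].) If a compact locally conformally flat manifold of dimension $m\geq 3$ has nonnegative scalar curvature, then its developing map to $S^m$ is injective, and the boundary of the image has zero Newtonian capacity.

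**(S)** (Sullivan [S].) Let $\Lambda$ be the limit set of a nonelementary convex cocompact Kleinian group, and let $\delta$ be its Hausdorff dimension. Then $\mu=\mathcal H^\delta|_\Lambda$ is finite and nonzero, and $\mu(B(x,r))\le Cr^\delta$.

**(K)** (Kapovich [K, Theorem 1.3].) If the Hausdorff and topological dimensions of such a limit set both equal $d$, then it is a round $d$-sphere.

## 2. The focal polynomial

Extend the Euclidean product complex bilinearly to $\mathbb C^{2n}$, and put $Q(p)=p\cdot p$. Let $Z$ be the space of linear orthogonal complex structures on $\mathbb R^{2n}$. Taking $(-i)$-eigenspaces identifies $Z$ with the projective manifold of maximal isotropic subspaces of $\mathbb C^{2n}$. For $n=3$, each component of $Z$ is $\mathbb{CP}^3$.

Let $J:U\to Z$ be an OCS on an open set $U\subset\mathbb R^{2n}$. Integrability means that $J:(U,J)\to Z$ is holomorphic [BW, §2], that is,
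$$\partial_{J\xi}J=J\,\partial_\xi J. \tag{1}$$
Let $L_x$ be the $(-i)$-eigenspace of $J_x$. We always write its elements as
$$v=-J_xy+iy,\qquad y\in\mathbb R^{2n}.$$
Define
$$Y=\{(x,p)\in U\times\mathbb C^{2n}:p\in x+L_x\},\qquad \Phi(x,p)=p.$$

### Baird–Wood coordinates

Put the origin at a given point of $U$, and take unitary linear coordinates $q\in\mathbb C^n$ for $J$ at that point. The functions $(q,\bar q)$ extend to complex linear coordinates $(p',p'')$ on $\mathbb C^{2n}$. Near the origin,
$$L_x=\{(Mw,w):w\in\mathbb C^n\},$$
where $M$ is a skew-symmetric matrix of $J$-holomorphic functions vanishing at $0$.

The map $z=q-M\bar q$ is annihilated by $L_x$, so it is holomorphic. Since $dz=dq$ at $0$, it is a holomorphic chart. We obtain the Baird–Wood equation
$$q=z+M(z)\bar q .$$
Thus $Y$ is a complex submanifold of $(U,J)\times\mathbb C^{2n}$, with coordinates $z$ and $w=p''$. The map $\Phi$ and its holomorphic Jacobian are
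$$\Phi(z,w)=(z+M(z)w,\;w),\qquad \kappa(z,w)=\det\big(I+\partial_z(M(z)w)\big).$$
Inverting $\Phi$ near $(0,0)$ shows that $J$ is real analytic.

### An intrinsic form of the Jacobian

For $v\in L_x$, define $A_x(v)\xi=-(\partial_\xi J)y$. By (1), $A_x(v)$ is a complex linear endomorphism of $(\mathbb R^{2n},J_x)$. Since $\partial_\xi J$ anticommutes with $J$, we have $A_x(iv)=J_xA_x(v)$. Hence
$$f_x(v)=\det\nolimits_{\mathbb C}\big(I+A_x(v)\big)$$
is a complex polynomial on $L_x$ with $f_x(0)=1$. We call it the *focal polynomial*.

For $\lambda\in\mathbb R^{2n}\setminus\{x\}$ and $v\in L_x$ we have
$$Q(x+v-\lambda)=|x-\lambda|^2\big(1+\ell_\lambda(v)\big),\qquad \ell_\lambda(v)=\frac{2(x-\lambda)\cdot v}{|x-\lambda|^2}. \tag{2}$$
A real covector is determined by its restriction to $L_x$. So for fixed $x$, the linear forms $\ell_\lambda$ on $L_x$ are nonzero and pairwise distinct.

A Möbius map $\varphi$ and its conformal factor $\rho=|\varphi'|$ extend rationally to $\mathbb C^{2n}$. If $\varphi(x)$ is finite, then for $v\in L_x$,
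$$\varphi(x+v)=\varphi(x)+\tilde v,\qquad \tilde v=\frac{d\varphi_x(v)}{1+\ell(v)},\qquad \rho(x+v)=\frac{\rho(x)}{1+\ell(v)}. \tag{3}$$
Here $\ell=0$ if $\varphi$ is a similarity, and otherwise $\ell=\ell_\lambda$ with $\lambda=\varphi^{-1}(\infty)$. For an inversion, (3) follows at once from (2). The general case follows by composing with a similarity.

**Lemma 1.**

(a) *The image of $A_x(v)$ is orthogonal to $y$ and $J_xy$. In particular, $\deg f_x\le n-1$.*

(b) *In Baird–Wood coordinates, $f_x(v)=\kappa(z,\bar q+v'')/\kappa(z,\bar q)$.*

(c) *The focal polynomial $\tilde f$ of $\varphi_*J$ satisfies $\tilde f_{\varphi(x)}(\tilde v)=(1+\ell(v))^{1-n}f_x(v)$.*

(d) *$J$ is balanced if and only if the linear part of every $f_x$ vanishes.*

*Proof.* (a) The image is $J_x$-invariant, and it is orthogonal to $y$ because $\partial_\xi J$ is skew. So $\det_{\mathbb C} A_x(v)=0$.

(b) In the real coordinates $(x,y)$ on $Y$, we have $\Phi=(x-J_xy)+iy$. Its real Jacobian is $\det_{\mathbb R}(I+A_x(v))=|f_x(v)|^2$. The coordinate change $(x,y)\mapsto(z,w)$ has a Jacobian depending only on $x$. So for fixed $x$, the polynomials $f_x(v)$ and $\kappa(z,\bar q+v'')$ have proportional moduli, and hence are proportional.

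(c) The map $(x,v)\mapsto(\varphi(x),\tilde v)$ has absolute real Jacobian $\rho(x)^{4n}|1+\ell|^{-2n-2}$. The map $\varphi$ of $\mathbb C^{2n}$ has real Jacobian $|\rho(x+v)|^{4n}$ at $x+v$. The chain rule applied to (3) gives
$$|\tilde f|^2\,|1+\ell|^{-2n-2}=|1+\ell|^{-4n}\,|f|^2 .$$
Thus the two sides of (c) have equal moduli. They are holomorphic in $v$ and agree at $v=0$, so they are equal.

(d) The linear part is $\operatorname{tr}_{\mathbb C}A_x(v)$. Twice its real part is $\operatorname{tr}_{\mathbb R}A_x(v)=y\cdot\sum_j(\partial_jJ)e_j$. ∎

## 3. Factoring the powers of the Laplacian

For a smooth complex function $u$ and $v\in L_x$, let $u(x+tv)$ denote the formal Taylor series $\sum_j t^j\partial_v^ju(x)/j!$. The vector $v$ is held constant when differentiating. Define $D_k$ by
$$u(x+tv)\,f_x(tv)=\sum_{k\ge0}t^k\,D_ku(x;v).$$
Then $D_ku(x;\cdot)$ is a homogeneous polynomial of degree $k$ on $L_x$. Let $\langle D_ku_1,D_ku_2\rangle(x)$ be the average of $D_ku_1\,\overline{D_ku_2}$ over $|y|=1$.

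The next proposition is the precise form of Theorem C.

**Proposition 2.**

(a) *If $u_1,u_2$ are smooth on $U$ and $u_2$ has compact support, then*
$$\int\langle D_ku_1,D_ku_2\rangle\,dx=c_k\int\big((-\Delta)^ku_1\big)\,\overline{u_2}\,dx .$$

(b) *Let $\varphi$ be Möbius, let $\tilde D_k$ be the operator of $\varphi_*J$, and let $u_j=\rho^{\,n-k}\,\tilde u_j\circ\varphi$. Then, as densities,*
$$\langle D_ku_1,D_ku_2\rangle\,dx=\varphi^*\big(\langle \tilde D_k\tilde u_1,\tilde D_k\tilde u_2\rangle\,dx\big).$$

*Proof.* (a) By a cutoff and polarization, we may assume $u_1=u_2=u\in C_c^\infty(U)$. Extend $u$ to $\mathbb C^{2n}$ by
$$E(x+iy)=\sum_{j\le2k}\frac{i^j}{j!}\,\partial_y^ju(x).$$
Choose an open set $U'$ with $\operatorname{supp}u\subset U'\Subset U$. For $|y|=1$ and all sufficiently small real $t$, uniformly in $y$, the map $x\mapsto x-tJ_xy$ is a diffeomorphism of $U'$ onto a set containing $\operatorname{supp}u$. Its Jacobian is $|f_x(tv)|^2$. Therefore
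$$\int_{\mathbb R^{2n}}|E(x+ity)|^2dx=\int_{U'}|E(x+tv)\,f_x(tv)|^2dx . \tag{4}$$
We average over $|y|=1$ and compare coefficients of $t^{2k}$.

Taylor's formula gives
$$E(x+tv)f_x(tv)=\sum_{j\le2k}t^jD_ju(x;v)+O(t^{2k+1}).$$
For fixed $x$, the average is invariant under $v\mapsto e^{i\theta}v$, so terms of different degrees are orthogonal. The coefficient on the right of (4) is thus $\int|D_ku|^2$.

By Plancherel's theorem, the left side of (4) is $\int|\hat u(\xi)|^2\big(\sum_{j\le 2k}(-ty\cdot\xi)^j/j!\big)^2d\xi$. Its coefficient of $t^{2k}$ is $\int|\hat u|^2(2y\cdot\xi)^{2k}/(2k)!$. The average of $(2y\cdot\xi)^{2k}/(2k)!$ over $S^{2n-1}$ is
$$\frac{4^k}{(2k)!}\cdot\frac{1\cdot3\cdots(2k-1)}{2n(2n+2)\cdots(2n+2k-2)}\,|\xi|^{2k}=c_k|\xi|^{2k}.$$
This proves (a).

(b) Let $u=\rho^{n-k}\tilde u\circ\varphi$. By (3) and Lemma 1(c), as formal series in $t$,
$$u(x+tv)f_x(tv)=\rho(x)^{n-k}\sum_{j\ge0}t^j\,(1+t\ell(v))^{k-1-j}\,\tilde D_j\tilde u(\varphi(x);d\varphi_xv).$$
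The terms with $j<k$ are polynomials in $t$ of degree at most $k-1$. The terms with $j>k$ are divisible by $t^{k+1}$. Hence
$$D_ku(x;v)=\rho(x)^{n-k}\,\tilde D_k\tilde u(\varphi(x);d\varphi_xv).$$
Since $d\varphi_x$ multiplies lengths by $\rho(x)$, the inner product acquires the factor $\rho^{2(n-k)}\rho^{2k}=\rho^{2n}$. ∎

Both statements extend componentwise to functions with values in a Hilbert space.

**Corollary 3.** *Let a nontrivial group $\Gamma$ of Möbius maps act freely, properly discontinuously and cocompactly on an open set $\Omega\subset S^{2n}=\mathbb R^{2n}\cup\{\infty\}$, preserving an OCS. Let $u$ be a smooth map from $\Omega\setminus\{\infty\}$ to a Hilbert space, with $\Delta^ku=0$. Suppose that for each $\gamma\in\Gamma$ there is a unitary operator $T_\gamma$ with*
$$u(x)=|\gamma'(x)|^{n-k}\,T_\gamma\, u(\gamma x)$$
*whenever $x$ and $\gamma x$ are finite. Then $D_ku=0$.*

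*Proof.* The set $\Omega\setminus\{\infty\}$ maps onto $\Omega/\Gamma$. So there is $0\le\chi\in C_c^\infty(\Omega\setminus\{\infty\})$ with $\sum_\gamma\chi\circ\gamma=1$. Parts (b) and (a) of Proposition 2 give
$$\begin{aligned}\int\chi|D_ku|^2&=\sum_\gamma\int\chi\,\big\langle D_ku,D_k((\chi\circ\gamma)u)\big\rangle
=\sum_\gamma\int(\chi\circ\gamma^{-1})\big\langle D_ku,D_k(\chi u)\big\rangle\\
&=\int\langle D_ku,D_k(\chi u)\rangle=c_k\int\langle(-\Delta)^ku,\chi u\rangle=0 .\end{aligned}$$
The sums are finite. Thus $D_ku=0$ where $\chi>0$, and hence everywhere by equivariance. ∎

## 4. Small singular sets

In this section $n\ge3$, the set $\Lambda\subset S^{2n}$ is closed with $\mathcal H^2(\Lambda)=0$, and $J$ is an OCS on $\Omega=S^{2n}\setminus\Lambda$. The topological dimension of $\Lambda$ is then at most one. By Alexander duality, $\Omega$ is connected and $H^2(\Omega;\mathbb R)=0$.

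For $p=b+iy\in\mathbb C^{2n}$, put
$$\Sigma_p=\{x\in\mathbb R^{2n}:Q(p-x)=0\}=\{x:|x-b|=|y|,\ (x-b)\cdot y=0\}.$$
This is a round $(2n-2)$-sphere when $y\neq0$. The fibre $\Phi^{-1}(p)$ is identified with
$$\{x\in\Omega\cap\mathbb R^{2n}:\ x=b+J_xy\}\subset\Sigma_p. \tag{5}$$

**Lemma 4.** *If $\Sigma_p\subset\Omega$, then $\Phi^{-1}(p)$ is finite.*

*Proof.* We adapt the argument of Blanchard and LeBrun. The set (5) is a compact analytic subset of $(\Omega,J)$. The holomorphic map $J$ is injective on it, because $x$ is the only real point of $p+L_x$. Let $\omega_Z$ be a Kähler form on $Z$. On a component of dimension $d>0$, the form $(J^*\omega_Z)^d$ would have positive integral. But $H^2(\Omega\setminus\{\infty\};\mathbb R)=0$, so this form is exact, contradicting Stokes' theorem. ∎

Call $\lambda\in S^{2n}$ a *pole* of $J$ if $f\equiv1$ in a stereographic chart that sends $\lambda$ to $\infty$. By Lemma 1(c), the choice of such a chart does not matter.

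**Proposition 5.** *Assume in addition that $n=3$ or that $\Lambda$ is totally disconnected. Then $J$ has exactly one pole, and it lies in $\Lambda$. In a chart sending the pole to $\infty$, the structure $J$ is balanced and $\Phi$ is injective.*

*Proof.* In Steps 1–4 we fix any stereographic chart and add $\infty$ to $\Lambda$. This preserves the hypotheses. Let
$$N=\{p\in\mathbb C^{2n}:\Sigma_p\cap\Lambda\ne\emptyset\}.$$
This set is closed.

**Step 1. Every regular value of $\Phi$ outside $N$ has exactly one preimage, and every critical value lies in $N$.**

Let $p=b+iy\notin N$ be a regular value. The case $y=0$ is clear, so assume $y\ne0$. Define $G:\Omega\to\Sigma_p$ by $G(x)=b+J_xy$.

The self-map $G|_{\Sigma_p}$ has degree zero. If $\Lambda$ is totally disconnected, this holds because $H_{2n-2}(\Omega)\cong\check H^1(\Lambda)=0$. If $n=3$, it holds because $G$ factors through $\mathbb{CP}^3$, and every map $S^4\to\mathbb{CP}^3$ is zero on $H^4$. So the Lefschetz number of $G|_{\Sigma_p}$ is $1$.

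By (5), the fixed points are the preimages of $p$. At a fixed point, $dG=-A_x(v)$, and the image of this map lies in $T_x\Sigma_p=\{y,J_xy\}^\perp$ by Lemma 1(a). Hence
$$\det\big((I-dG)|_{T_x\Sigma_p}\big)=\det\nolimits_{\mathbb R}(I+A_x(v))=|f_x(v)|^2>0 .$$
Every fixed point has index $+1$, so there is exactly one.

Now suppose a critical point maps outside $N$. It is isolated in its fibre by Lemma 4. Near it, the holomorphic map $\Phi$ is a branched covering of degree at least two. By Sard's theorem, some regular value outside $N$ then has two preimages, a contradiction.

**Step 2. If $P$ is a holomorphic map from a ball $B\subset\mathbb C^d$, $d\geq1$, into $N$, then $Q(P-\lambda)\equiv0$ for some finite $\lambda\in\Lambda$.**

Suppose not. Given $\eta\in B$, choose $\lambda\in\Lambda$ with $Q(P(\eta)-\lambda)=0$. The vanishing order is finite. So some $\eta$-derivative $F$ of $Q(P(\eta)-\lambda)$, possibly of order zero, satisfies $F=0$ and $\partial F/\partial\eta_j\ne0$ at $(\eta,\lambda)$ for some $j$.

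By the implicit function theorem, all such pairs $(\eta,\lambda)$ lie on countably many smooth graphs $\eta_j=\psi(\eta',\lambda)$, where $\eta'$ denotes the remaining coordinates. For fixed $\eta'$, the set $\psi(\eta',\Lambda)\subset\mathbb C$ has zero area, since $\mathcal H^2(\Lambda)=0$. By Fubini's theorem $B$ has measure zero, which is absurd.

In particular, $N$ has empty interior.

**Step 3. The focal polynomial is a product of linear factors.**

For finite $\lambda\in\Lambda$, let $H_\lambda\subset Y$ be the zero set of the holomorphic function $Q(\Phi-\lambda)$. By (2), it is a smooth connected hypersurface that meets the fibre over $x$ in the hyperplane $1+\ell_\lambda=0$.

By Step 1, $\Phi$ maps its ramification divisor into $N$. Apply Step 2 to a ball in the regular part of an irreducible component. It shows that the component equals some $H_\lambda$. Let $k_\lambda$ be its multiplicity. Restricting the Jacobian to a fibre and using Lemma 1(a) and (b), we obtain
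$$f_x(v)=\prod_\lambda(1+\ell_\lambda(v))^{k_\lambda},\qquad\sum_\lambda k_\lambda\le n-1 . \tag{6}$$
The finitely many points $\lambda$ and the positive integers $k_\lambda$ do not depend on $x$.

**Step 4. There is a pole.**

Let $u(x)=\prod_\lambda|x-\lambda|^{-2k_\lambda}$. By (2) and (6), $u(x+v)f_x(v)=u(x)$, so $D_1u=0$. Proposition 2(a) gives $\Delta u=0$ on the dense set $\Omega$.

If the product is empty, then $\infty$ is a pole. Otherwise, near a point $\lambda$ that occurs, write $u=|x-\lambda|^{-2k}\psi$ with $k=k_\lambda$ and $\psi$ smooth and positive. Then
$$\Delta u=4k(k+1-n)\,\psi(\lambda)\,|x-\lambda|^{-2k-2}+O(|x-\lambda|^{-2k-1}).$$
So $k=n-1$, and $f_x=(1+\ell_\lambda)^{n-1}$ by (6). By Lemma 1(c), $\lambda$ is a pole.

**Step 5. The remaining assertions.**

Return to the original $\Lambda$, and take a chart in which $\infty$ is a pole. Invert in the unit sphere about any $\lambda\in\mathbb R^{2n}$, which exchanges $\lambda$ and $\infty$. By Lemma 1(c), applied to the inverse change of chart, the new focal polynomial is $(1+\ell_\lambda)^{n-1}$.

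This polynomial is not $1$, so the pole is unique. Its linear part is unbounded as $x\to\lambda$, so $J$ cannot be smooth at the pole. Thus the pole lies in $\Lambda$.

In the chart with $f\equiv1$, the structure $J$ is balanced by Lemma 1(d), and $\Phi$ is a local biholomorphism. If some point had two preimages, so would all nearby points. Some of these lie outside $N$, contradicting Step 1. ∎

Taking $\Lambda=\{\infty\}$ proves **Theorem B(1)**.

## 5. Structures invariant under a contraction

**Proposition 6.** *Let $J$ be a balanced OCS on $\mathbb R^{2n}\setminus\{0\}$, $n\ge3$, invariant under a linear similarity of ratio $r<1$. Then either $J$ or its image under the inversion $x\mapsto x/|x|^2$ is constant.*

*Proof.* **Step 1. $J$ is invariant under all dilations.**

A holomorphic map from a balanced manifold to a Kähler manifold is harmonic (Lichnerowicz [Li]). So $J:\mathbb R^{2n}\setminus\{0\}\to Z$ is harmonic for the $O(2n)$-invariant metric on $Z$. Its stress tensor $|dJ|^2\delta_{ij}-2\langle\partial_iJ,\partial_jJ\rangle$ is therefore divergence free.

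Let $e(x)=x$ be the radial field, and put
$$X=|x|^{2-2n}\Big(|dJ|^2x-2\sum_j\langle\partial_eJ,\partial_jJ\rangle e_j\Big).$$
Then $\operatorname{div}X=4(n-1)|x|^{-2n}|\partial_eJ|^2$. By invariance under the similarity, the fluxes of $X$ through $|x|=r$ and $|x|=1$ agree. So $\partial_eJ=0$ on this annulus, and hence everywhere.

**Step 2. A compact quotient.**

By (1), $\partial_{Je}J=0$ as well. Thus $J$ is constant on each punctured plane $P_x\setminus\{0\}$, where $P_x=\operatorname{span}(x,J_xx)$.

The field $e$ is real holomorphic, since its flow preserves $J$. So $e$ and $Je$ generate a free proper holomorphic $\mathbb C^*$-action whose orbits are these punctured planes. The quotient $B=S^{2n-1}/S^1$ is a compact complex manifold of dimension $n-1$. The planes form a complex line bundle $P$ on $B$. By the Gysin sequence, $c_1(P)$ spans $H^2(B;\mathbb R)\cong\mathbb R$.

Let $J'$ be the image of $J$ under inversion. It equals $-J_x$ on $P_x$ and $J_x$ on $F_x=P_x^\perp$. Inversion is a biholomorphism between the two structures, and $J'_{x/|x|^2}=J'_x$. So both $J$ and $J'$ descend to holomorphic maps $B\to Z$. The pair $(J,J')$ is injective on $B$, since $P_x$ is the image of $J_x-J'_x$.

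Let $E$ and $E'$ be the pullbacks by $J$ and $J'$ of the universal quotient bundle $\mathbb C^{2n}/L$. They are globally generated, and $\det E\otimes\det E'$ is ample. As smooth complex bundles,
$$E\cong P\oplus F,\qquad E'\cong\bar P\oplus F .$$

**Step 3. A Chern class computation.**

One of the classes $-c_1(P)$ and $-c_1(\bar P)$ is a Kähler class. The two cases are symmetric, so suppose that $h=-c_1(P)$ is Kähler.

Project a fixed vector $x_0\ne0$ orthogonally to $F$. This section vanishes only at the plane through $x_0$. Its pullback to $\mathbb R^{2n}\setminus\{0\}$ is $x\mapsto\operatorname{pr}_{F_x}(x_0-x)$, so the zero is transverse. Since $c(F)=c(E)/(1-h)$, we get
$$\pm1=\int_Bc_{n-1}(F)=\sum_{j=0}^{n-1}\int_Bc_j(E)\,h^{n-1-j}.$$
All terms are nonnegative, because $E$ is globally generated. The term $j=0$ is a positive integer. Therefore $\int_Bc_1(E)h^{n-2}=0$. The class $c_1(E)$ is represented by the pullback under $J$ of a Kähler form on $Z$, so $J$ is constant. In the other case $J'$ is constant. ∎

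## 6. Proof of Theorem A

### 6.1. Uniformization

Let $\phi\in C^\infty(M)$. In a conformal chart with $g=e^{2\sigma}|dx|^2$, put $u=e^{(n-1)\sigma}\phi$. Transition maps between such charts are Möbius. By Proposition 2(b), $|D_1u|^2dx$ is a well-defined density on $M$. Proposition 2(a) and a partition of unity give
$$c_1\int_M(\mathcal L_g\phi)\,\bar\phi\,dv_g=\int_M|D_1u|^2dx\ge0,$$
where $\mathcal L_g$ is the conformal Laplacian. After a conformal change by its first eigenfunction, we may assume that $g$ has nonnegative scalar curvature.

By (SY), $M=\Omega/\Gamma$ for a domain $\Omega\subset S^{2n}$ and a discrete Möbius group $\Gamma$ acting freely and properly discontinuously on $\Omega$. The group preserves the lifts of $J$ and $g$.

A closed set of zero capacity does not separate the sphere. So $\Lambda=S^{2n}\setminus\Omega$ equals $\partial\Omega$. It has zero capacity, and its Hausdorff dimension satisfies
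$$\delta\le2n-2 .$$
Since $\Omega/\Gamma$ is compact and $\Omega$ is dense, $\Lambda$ is the limit set of $\Gamma$.

The next lemma does not use $J$. Results of this type are due to Izeki and to Chang, Qing and Yang; we include a direct proof.

**Lemma 7.** *If $\Lambda$ is infinite, then $\Gamma$ is convex cocompact.*

*Proof.* Put $m=2n$, and write $g=e^{2\sigma}g_{S^m}$ on $\Omega\subset S^m\subset\mathbb R^{m+1}$. For nonzero $\zeta=(\zeta_0,\zeta')\in\mathbb R\times\mathbb R^{m+1}$ with $\zeta_0\ge|\zeta'|$, define
$$h_\zeta(x)=e^{\sigma(x)}(\zeta_0-\zeta'\cdot x).$$
This function has at most one zero. The metric $g_\zeta=h_\zeta^{-2}g$ has constant curvature $\zeta_0^2-|\zeta'|^2$. For $\zeta$ in the hyperboloid $\mathbb H^{m+1}=\{\zeta_0^2-|\zeta'|^2=1\}$, it is the unit round metric seen from $\zeta$, and $h_{\gamma\zeta}\circ\gamma=h_\zeta$ for $\gamma\in\Gamma$. All constants below are independent of $\zeta$.

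Let $\zeta\in\mathbb H^{m+1}$ and $\psi=h_\zeta^{\,n-1}$. Nonnegative scalar curvature of $g$ means that $-\Delta\psi+n(n-1)\psi\ge0$ in the metric $g_\zeta$. Multiplying by $\eta^2/\psi$, with $\eta\in C_c^\infty(\Omega)$, gives in that metric
$$\int\eta^2|d\log\psi|^2\le4\int|d\eta|^2+2n(n-1)\int\eta^2 .$$
Since $\Lambda$ has zero capacity, we can let $\eta\to1$ in $W^{1,2}(S^m)$. In terms of $g$, the result is
$$\int_\Omega|dh_\zeta|_g^2\,h_\zeta^{-m}\,dv_g\le C . \tag{7}$$

Choose a compact set $K\subset\Omega$ whose interior maps onto $M$. For no $\zeta$ in the closed cone does $dh_\zeta$ vanish on $K$. Otherwise $g$ would have constant nonnegative curvature, and $\Lambda$ would have at most one point. By homogeneity and compactness of the slice $\zeta_0=1$, we have
$$\int_K|dh_\zeta|^2_g\,dv_g\ge c\,\zeta_0^2,\qquad h_\zeta\le C\zeta_0\ \text{ on }K.$$
The translates of $K$ have bounded overlap. So (7) implies
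$$\sum_{\gamma\in\Gamma}(\gamma\zeta)_0^{\,2-m}\le C\qquad(\zeta\in\mathbb H^{m+1}). \tag{8}$$

Now let $\zeta$ lie in the hyperbolic convex hull of $\Lambda$. Then $\zeta'/\zeta_0$ lies in the Euclidean convex hull of $\Lambda$. Since $1-\lambda\cdot x\ge c$ for $\lambda\in\Lambda$ and $x\in K$, we have $h_\zeta\ge c\,\zeta_0$ on $K$. The same holds for each $\gamma\zeta$. By (8),
$$\operatorname{Vol}(S^m)=\int_\Omega h_\zeta^{-m}dv_g\le C\sum_\gamma(\gamma\zeta)_0^{-m}\le C\Big(\min_\gamma\,(\gamma\zeta)_0\Big)^{-2}.$$
So some translate of $\zeta$ lies in a fixed compact set. ∎

### 6.2. The limit set has dimension at most one

Suppose that $\delta>1$. Put $a=\lceil\delta/2\rceil$ and $k=n-a$. Since $1<\delta\le2n-2$, we have
$$1\le a\le n-1,\qquad a<\delta\le2a .$$

Choose a chart with $\infty\in\Omega$, so that $\Lambda\subset\mathbb R^{2n}$ is compact. Let $\mu=\mathcal H^\delta|_\Lambda$. By Lemma 7, (S) applies to $\mu$. Moreover $d\mu(\gamma\lambda)=|\gamma'(\lambda)|^\delta d\mu(\lambda)$.

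For $\phi\in C(\Lambda)$, define
$$\|\phi\|^2=\begin{cases}\displaystyle\int|\phi|^2\,d\mu&\text{if }\delta=2a,\\[3mm]\displaystyle\iint\frac{\phi(\lambda)\overline{\phi(\lambda')}}{|\lambda-\lambda'|^{2(\delta-a)}}\,d\mu(\lambda)\,d\mu(\lambda')&\text{if }\delta<2a.\end{cases}$$
These are modelled on the norms of the principal and complementary series of the Möbius group.

In the second case $0<2(\delta-a)<\delta<2n$. The integral converges absolutely by (S). It is positive unless $\phi\mu=0$, by strict positivity of Riesz energy [La, Theorem 1.15]. So in both cases $\|\phi\|\le C\sup|\phi|$, and $\|\phi\|=0$ only if $\phi=0$ on $\operatorname{supp}\mu$. Let $V$ be the associated Hilbert space.

Möbius maps satisfy
$$|\gamma x-\gamma\lambda|^2=|\gamma'(x)|\,|\gamma'(\lambda)|\,|x-\lambda|^2 . \tag{9}$$
By (9) and the transformation rule for $\mu$, the operators $T_\gamma\phi=|\gamma'|^a\,\phi\circ\gamma$ are unitary on $V$.

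Define a smooth map $u:\Omega\setminus\{\infty\}\to V$ by
$$u(x)(\lambda)=|x-\lambda|^{-2a}.$$
By (9), $u(x)=|\gamma'(x)|^{a}\,T_\gamma u(\gamma x)$. Also $\Delta^ku=0$, because $\Delta^k|x|^{2k-2n}=0$ away from the origin. Corollary 3 gives $D_ku=0$.

Fix $x$, and let $f^{(j)}$ be the part of $f_x$ of degree $j$. By (2), the equation $D_ku=0$ says that for every $\lambda\in\operatorname{supp}\mu$,
$$\sum_{j=0}^k\binom{-a}{j}\,f^{(k-j)}\,\ell_\lambda^{\,j}=0$$
in the ring of polynomials on $L_x$. This is an equation of degree $k$ for $\ell_\lambda$ over an integral domain, with leading coefficient $\binom{-a}{k}\ne0$. It has at most $k$ solutions. The forms $\ell_\lambda$ are distinct, so $\operatorname{supp}\mu$ is finite. But $\mu$ is nonzero and has no atoms, a contradiction. Hence $\delta\le1$.

### 6.3. The limit set is totally disconnected

Suppose not. Then its topological and Hausdorff dimensions both equal one. By Lemma 7 and (K), it is a round circle.

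Choose a chart in which $\Lambda=\mathbb Re\cup\{\infty\}$ for a unit vector $e$. Let $r$ be the distance to this line, and put $\nu=\nabla r$. The metric $r^{-2}|dx|^2$ is invariant under every Möbius map preserving $\Lambda$. So $u=1/r$ satisfies $u=|\gamma'|\,u\circ\gamma$. Also $\Delta^{n-1}u=0$ on $\Omega$, because $1/r$ is a multiple of the fundamental solution of $\Delta^{n-1}$ on $\mathbb R^{2n-1}$. Corollary 3 gives $D_{n-1}u=0$.

Extend $u$ holomorphically near a point $x\in\Omega$, and use Baird–Wood coordinates centred at $x$. By Lemma 1(b), all $w$-derivatives of order $n-1$ of the holomorphic function $(u\circ\Phi)\,\kappa$ vanish on the maximal totally real submanifold $\Phi^{-1}(\mathbb R^{2n})$. They therefore vanish identically near $(0,0)$. So $u(x+v)f_x(v)$ is a polynomial in $v\in L_x$, and $r(x+v)$ is rational in $v$.

Since $Q(v)=0$, we have
$$r(x+v)^2=r^2+2r\,\nu\cdot v-(e\cdot v)^2 .$$
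A polynomial with a rational square root is the square of a polynomial. Comparing constant and linear terms, that polynomial must be $\pm(r+\nu\cdot v)$. Hence $(\nu\cdot v)^2+(e\cdot v)^2=0$ on $L_x$. So one of the vectors $\nu\pm ie$ lies in $L_x^\perp=L_x$, which means that $J_xe=\pm\nu$.

The sign is constant on the connected set $\Omega$. Replacing $e$ by $-e$ if necessary, we have $J_xe=\nu$ everywhere. For $p=ie$, the sphere $\Sigma_p\subset\Omega$ is the unit sphere of $e^\perp$, and each of its points satisfies $x=J_xe$. By (5), $\Phi^{-1}(p)$ is infinite. This contradicts Lemma 4.

### 6.4. Conclusion

Proposition 5 now applies. The pole of $J$ is unique, so $\Gamma$ fixes it. Send it to $\infty$. Then $\Omega\subset\mathbb R^{2n}$, the structure $J$ is balanced, and $\Gamma$ consists of similarities.

If all these similarities are isometries, the Euclidean metric descends to $M$. This is case 1.

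Otherwise $\Gamma$ contains a contraction, which we may write as $\gamma(x)=rOx$ with $r<1$ and $O$ orthogonal. For $\alpha(x)=Sx+b$ in $\Gamma$,
$$\gamma^j\alpha\gamma^{-j}(x)=O^jSO^{-j}x+r^jO^jb .$$
If $b\ne0$, these elements, for $j\geq1$, are distinct and lie in a compact set of similarities. That contradicts discreteness. So $\Gamma$ fixes $0$, and $0\notin\Omega$ because the action is free.

The metric $|x|^{-2}|dx|^2$ descends to the compact manifold $M$, so it is complete on $\Omega$. Hence $\Omega=\mathbb R^{2n}\setminus\{0\}$. By Proposition 6, $J$ is constant, after an inversion if necessary. Then $\Gamma$ consists of complex linear similarities. This is case 2. ∎

## 7. Proof of Theorem B(2)

By Proposition 5, we may assume that $\infty\in\Lambda$, that $f\equiv1$, and that $\Phi$ is injective. A constant structure is a warped product, so assume $J$ is not constant. Take Baird–Wood coordinates at a point where $dJ\ne0$. By Lemma 1(b), $\kappa$ does not depend on $w$, so $\kappa\equiv1$.

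Write $M(z)w=\beta(z)\times w$, and put $S=\partial\beta/\partial z$. If $[w]$ denotes the matrix of $\xi\mapsto w\times\xi$, then
$$1=\kappa=\det(I-[w]S)=1-\operatorname{tr}([w]S)+w^T(\operatorname{adj}S)\,w .$$
Thus $S$ is symmetric. Then $\operatorname{adj}S$ is symmetric too, and so it vanishes. Hence $S$ has rank one near the origin.

Locally, therefore, $\beta=c\circ\tau$, where $\tau$ is a holomorphic submersion with connected fibres onto a disc and $c$ is an embedded holomorphic curve. Symmetry of $S$ makes the gradient of $\tau$ proportional to $c'(\tau)$. So the level set $\tau=s$ is an open part of a plane $c'(s)\cdot z=d(s)$. Let $J_s$ and $L_s$ be the values of $J$ and $L$ on this level set.

Consider the complex affine hyperplane
$$\Pi_s=\{p\in\mathbb C^6:\ c'(s)\cdot(p'-c(s)\times p'')=d(s)\}.$$
It equals $R_s+L_s$, where $R_s=\Pi_s\cap\mathbb R^6$ is a real affine $4$-plane that is complex for $J_s$. We have $J=J_s$ on an open part of $R_s$. The set $R_s\setminus\Lambda$ is connected, so analyticity gives $J=J_s$ on all of it.

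For $s\ne t$ we have $J_s\ne J_t$. Injectivity of $\Phi$ then implies
$$\Pi_s\cap\Pi_t\subset(\Lambda_0+L_s)\cup(\Lambda_0+L_t),\qquad \Lambda_0=\Lambda\setminus\{\infty\}.$$
The right side has $\mathcal H^8$-measure zero. A nonempty intersection of two affine hyperplanes in $\mathbb C^6$ has real dimension at least eight. So the hyperplanes $\Pi_s$ are disjoint, and hence parallel. The planes $R_s$ therefore have a common direction $W$.

We conclude that $JW=W$ and $\partial_\xi J=0$ for all $\xi\in W$. These identities hold on an open set, and hence on $\Omega$ by analyticity. Every translate of $W$ meets $\Omega$ in a nonempty connected set. So $J$ depends only on the component in $W^\perp$, and it is defined for every value of that component.

On the $2$-plane $W^\perp$, the structure $J$ is one of the two rotations by a right angle, and so it is constant. Its restriction to $W$ defines a map $F:W^\perp\cong\mathbb C\to\mathbb{CP}^1$, which is holomorphic by (1). Thus $J$ is the restriction of a warped product.

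**Sharpness.** Take $\beta(z)=z$. The equation $q=z+z\times\bar q$ has Jacobian $1+\bar q\cdot\bar q$, and where this is nonzero its solution defines an OCS [BW, §3.4]. The chart $\beta\mapsto[1:\beta]$ extends to an identification of a component of $Z$ with $\mathbb{CP}^3$ [BW, §2]. Solving for $z$ gives
$$J=\big[\,1+\bar q\cdot\bar q\ :\ q+\bar q\times q+|q|^2\bar q\,\big].$$
At a common zero of these coordinates, $q\cdot q=-1$. Taking the product of the vector entry with $q$ then gives $|q|=1$. So $q$ lies in the unit sphere $\Sigma$ of $i\mathbb R^3$.

Thus $J$ is smooth outside $\Lambda=\Sigma\cup\{\infty\}$, and it is integrable there by continuity. This set has finite $\mathcal H^2$-measure. The focal polynomial at the origin is the irreducible polynomial $1+w\cdot w$. By Step 5 of Proposition 5, a Möbius image of a warped product has focal polynomial $1$ or $(1+\ell_\lambda)^2$. So $J$ is not of that form. ∎
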